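\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf Sunflowers and the structure of large $L$-intersecting families for finite sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Deza--Erd\H{o}s--Frankl Theorem on $L$-intersecting families of $k$-subsets of an $n$-set holds for every $L$ once $n\geq k^C$, where $C$ is an absolute constant, and we describe the large non-trivial families in this range. The known range for general $L$ was exponential in $k$. We also prove that a family of more than $(k^Cm)^{s}$ sets of size $k$ with $s$ intersection sizes contains a sunflower with $m$ members. Both results are best possible up to the value of $C$. They follow from a Ramsey theorem for sets of vectors with few inner products.

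\medskip
\noindent{\em AMS classification:} 05D05, 05D10, 52C10

\noindent{\em Key words:} Deza--Erd\H{o}s--Frankl Theorem; $L$-intersecting family; sunflower; few-distance set
\end{abstract}

\section{Introduction}
Let $2\leq k\leq n$, and let $L=\{l_1<\cdots<l_s\}$ be a subset of $\{0,1,\ldots,k-1\}$. A family $\F\subseteq\binom{[n]}{k}$ is \emph{$L$-intersecting} if $|A\cap B|\in L$ for all distinct $A,B\in\F$. We call it \emph{trivial} if some $l_1$-set lies in all its members, and \emph{non-trivial} otherwise. The $t$-intersecting families correspond to $L=\{t,\ldots,k-1\}$. Put
$$
l_{s+1}=k,\qquad \pi_j=\prod_{i=j}^{s}\frac{n-l_i}{k-l_i}\quad(1\leq j\leq s+1).
$$

For $t$-intersecting families the basic questions have been answered for $n$ polynomial in $k$. The Erd\H{o}s--Ko--Rado bound \cite{EKR} holds for $n\geq(t+1)(k-t+1)$ \cite{Wilson}, and the largest non-trivial families were found by Hilton and Milner \cite{HM} for $t=1$ and by Ahlswede and Khachatrian \cite{AK} in general. Cao, Lv and Wang \cite{CLW} described all large maximal non-trivial families, again in a polynomial range, through a small family of $(t+1)$-sets which pairwise meet in $t$ elements.

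For arbitrary $L$, Ray-Chaudhuri and Wilson \cite{RW} proved that $|\F|\leq\binom ns$. Deza, Erd\H{o}s and Frankl \cite{DEF} proved for $n>n_0(k)$ that $|\F|\leq\pi_1$, that non-trivial families have size $O_k(\pi_2)$, and that larger families force divisibility conditions on $L$. Their bound is known for $n\geq2^kk^3$; see the surveys \cite{FT,Kup}. Polynomial ranges are known for special $L$. For example, Ago and Katona \cite{AgoK} recently obtained $n\geq k^{5/2}$ for $L=\{1,\ldots,s\}$ with $2\leq s\leq k-2$.

The exponential loss comes from sunflowers. An \emph{$m$-sunflower} consists of $m$ distinct sets whose pairwise intersections are all equal to one set, its \emph{kernel}. Sunflower lemmas which ignore $L$, such as those in \cite{ER,ALWZ}, must be exponential in $k$. For $s=1$, Deza \cite{Deza} proved that an $L$-intersecting family of at least $k^2-k+2$ sets of size $k$ is a sunflower. For general $s$, Chizewer \cite{Chi}, improving on Heged\H{u}s \cite{Heg}, found an $m$-sunflower in every such family of size greater than $(s+1)^k\max\{m-1,k^2-k+1\}^s$.

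In this paper, we remove the exponential dependence on $k$ from both problems, for all $L$ simultaneously. The following construction shows what one can hope for.

\medskip
\noindent\textbf{Family I.}\quad Let $q$ be a prime power and $d\geq2$. Take $s$ disjoint copies of the projective space $PG(d,q)$, and form all unions of $s$ hyperplanes, one from each copy.

\begin{remark}\label{rem1}
Family I is $k$-uniform with $k=s(q^d-1)/(q-1)$. It has $s$ intersection sizes and more than $(qk/s)^s$ members. It contains no $(q+2)$-sunflower, since a subspace of codimension two lies in only $q+1$ hyperplanes. If $s=1$ and $d=2$, then its size exceeds $\pi_1$ whenever $n\leq(k-1)(k^2-k+1)$.
\end{remark}

Our main results are as follows. In each of them $C$ is an absolute constant, so $s$ may grow with $k$.

\begin{thm}\label{main1}
Let $n\geq k^C$, and let $\F\subseteq\binom{[n]}k$ be $L$-intersecting. Then the following hold.
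\begin{itemize}
\item[{\rm(i)}] $|\F|\leq\pi_1$.
\item[{\rm(ii)}] If $s\geq2$ and $\F$ is non-trivial, then there is a family $\mathcal T$ of $l_2$-sets, pairwise meeting in exactly $l_1$ elements, such that all but at most $k^C\pi_3$ members of $\F$ contain a member of $\mathcal T$. Moreover,
$$|\mathcal T|\leq\max\{k-l_1+1,\ l_2^2-l_2+1\}\quad\text{and}\quad|\F|\leq|\mathcal T|\,\pi_2+k^C\pi_3.$$
\item[{\rm(iii)}] If $s\geq 2$ and $|\F|>k^C\pi_2$, then $(l_2-l_1)\mid(l_3-l_2)\mid\cdots\mid(k-l_s)$.
\end{itemize}
\end{thm}

\begin{thm}\label{main2}
Let $k,m\geq2$. Every $L$-intersecting family of more than $(k^Cm)^s$ sets of size $k$ contains an $m$-sunflower.
\end{thm}

By Remark~\ref{rem1}, both theorems are best possible up to the value of $C$, which we have not tried to optimize. We deduce them from a statement about vectors in which the dimension plays no role.

\begin{thm}\label{main3}
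Let $k,m\geq2$ and $s\geq1$. Let $X$ be a finite set of vectors in a Euclidean space, all of the same squared length, which is an integer at most $k$. Suppose that the inner products of distinct members of $X$ are integers and take at most $s$ values. If $|X|>(km)^{Cs}$, then $X$ contains $m$ vectors whose pairwise inner products are equal.
\end{thm}

Ramsey's theorem gives a bound exponential in $m$ here, and Keevash and Sudakov \cite{KS} remarked that much better Ramsey bounds should be expected for such geometric colourings. The closest earlier result is due to Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}. They found polynomially large cliques in graphs whose least eigenvalue is small in absolute value, which is essentially the case $s=2$. Bedert \cite{Bed} proved related polynomial bounds for cosine sums. From \cite{JMTZ} we take the ideas of playing entrywise products against the spectrum and of using the outcome for a density increment; Lemma~\ref{square} is a Schatten norm form of their recursion.

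To prove Theorem~\ref{main3}, we pass to a subset of $X$ which cannot be shrunk cheaply so as to lengthen its mean vector. If its inner products were not concentrated on one value, their moments would have to keep growing, whereas having few values forces the moments to level off. The meaning of ``cheaply'' must be adapted to the set of values, and this is what makes the exponent linear in $s$.

Section 2 contains three inequalities for kernels. In Section 3 we construct the weights which measure the cost of shrinking. Theorem~\ref{main3} is proved in Section 4, and Theorems~\ref{main1} and~\ref{main2} in Section 5. Logarithms are to base $2$.

\section{Inequalities for kernels}
Let $Z$ be a finite set with the uniform probability measure $\nu$. In Sections 2--4, a \emph{kernel} is a symmetric function $F:Z\times Z\to\mathbb R$. It acts on $L^2(\nu)$ by $(Ff)(u)=\E_vF(u,v)f(v)$, and $\|F\|_p$ denotes the $\ell^p$-norm of its eigenvalues. \emph{Powers and polynomials of kernels are taken entrywise}; thus $F^0$ is the constant $1$ and $\|F^0\|_p=1$.

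We use the following standard facts. We have $\|F\|_2^2=\E F^2$ and $|\E FF'|\leq\|F\|_{4/3}\|F'\|_4$. The norm $\|F\|_p$ is non-increasing in $p$, and its logarithm is convex in $1/p$. If $F$ is positive semidefinite, then so are its powers, and $\|F\|_1=\E_uF(u,u)$. If $|\sigma|\leq\alpha$ on $Z$, then entrywise multiplication by $\sigma(u)+\sigma(v)$ increases $\|\cdot\|_p$ by a factor of at most $2\alpha$.

\begin{lemma}\label{square}
If $K$ is a positive semidefinite kernel and $p\geq1$, then $\|K^2\|_p\geq\|K\|_p^2$.
\end{lemma}
\begin{proof}
Assume that $\|K\|_p=1$, and write $K(u,v)=\sum_i\lambda_i\phi_i(u)\phi_i(v)$ with orthonormal $\phi_i$. For positive semidefinite operators, $\|A+B\|_p^p\geq\|A\|_p^p+\|B\|_p^p$ \cite{McC}. Together with Jensen's inequality, this gives
$$
\|K^2\|_p^p\geq\sum_{i,j}\lambda_i^p\lambda_j^p(\E\phi_i^2\phi_j^2)^p\geq\Big(\E\big(\textstyle\sum_i\lambda_i^p\phi_i^2\big)^2\Big)^p\geq1.\qedhere
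$$
\end{proof}

\begin{lemma}\label{cycles}
Let $E\subseteq Z\times Z$ be symmetric of density $q$. Suppose that its density in $S\times S$ is at most $q\nu(S)^{-1/8}$ for every non-empty $S\subseteq Z$. Then $\|F\|_4\leq3q^{225/256}$ for every kernel $F$ with $|F|\leq1_E$.
\end{lemma}
\begin{proof}
Let $e(S,S')$ be the measure of $E\cap(S\times S')$, where $0<|S|\leq|S'|$. By averaging, there is $S''\subseteq S'$ with $|S''|=|S|$ and
$$e(S,S')\nu(S)/\nu(S')\leq e(S,S'')\leq q(2\nu(S))^{15/8}.$$
Hence $e(S,S')\leq4q(\nu(S)\nu(S'))^{7/8}$. Integrating over level sets and using concavity, we get
\begin{equation}\label{bil}
\ip f{1_Eg}\leq4q(\E f\cdot\E g)^{7/8}\qquad\text{for }f,g:Z\to[0,1].
\end{equation}
Let $f_u=1_E(u,\cdot)$ and $d_u=\E f_u$. If $d_u>0$, put $g_u=1_Ef_u/d_u$. By (\ref{bil}), $d_u\E g_u\leq4qd_u^{7/8}$, and so
$$\E(1_Ef_u)^2=d_u\ip{f_u}{1_Eg_u}\leq4qd_u(4qd_u^{7/8})^{7/8}\leq16q^{15/8}d_u^{7/4}.$$
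Also $\E d_u^2\leq4q^{15/8}$ by (\ref{bil}), whence $\E d_u^{7/4}\leq4q^{105/64}$. Since $\|F\|_4^4$ is an average over closed walks of length four, $\|F\|_4^4\leq\E_u\E(1_Ef_u)^2\leq64q^{225/64}$.
\end{proof}

The next lemma says that if vectors do not cluster in any direction, then the moments of their inner products grow. The sum in (\ref{purity}) below is the quantity behind the product test of Harrow and Montanaro \cite{HaMo}.

\begin{lemma}\label{growth}
For every $\Gamma\geq1$ there are $\gamma\in(0,1)$ and a positive integer $j_0$ with the following property. Let $\xi_u\in\mathbb R^N$ for $u\in Z$, let $K(u,v)=\ip{\xi_u}{\xi_v}$, and put $\mu_i=(\E K^i)^{1/i}$. Suppose that $j\geq j_0$ is even and
\begin{itemize}
\item[{\rm(a)}] $\|K^i\|_{4/3}\leq(\Gamma\mu_j)^i$ for $1\leq i\leq2j$;
\item[{\rm(b)}] $\E_u\ip{\xi_u}w^{4j}\leq(\gamma\mu_j)^{2j}$ for every unit vector $w$.
\end{itemize}
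Then $\mu_{2j}\geq1.1\mu_j$.
\end{lemma}
\begin{proof}
We may scale so that $\mu_j=1$. Then the symmetric tensor $\psi=\E_u\xi_u^{\otimes j}$ has Euclidean norm $1$. Let $g_1,\ldots,g_j$ be independent standard complex Gaussian vectors. Let $\psi_t$ be the contraction of $\psi$ with $g_1,\ldots,g_t$, and put $m_t=\E\|\psi_t\|^4$. For a linear map $A$ with singular values $s_i$,
\begin{equation}\label{gauss}
\E\|Ag_1\|^4=\Big(\sum s_i^2\Big)^2+\sum s_i^4.
\end{equation}
Hence $1\leq m_t\leq m_{t+1}\leq2m_t$. Likewise, any vector $G$ depending multilinearly on $g_1,\ldots,g_t$ satisfies $\E\|G\|^4\leq2^t(\E\|G\|^2)^2$.

We first relate $m_j$ to $\mu_{2j}$. Let $a_i$ be the inner product of $\psi\otimes\psi$ with the tensor obtained from it by exchanging $i$ indices between the two factors. Then $a_i=\tr(\Psi\Psi^T\Psi\Psi^T)\geq0$ for a flattening $\Psi$ of $\psi$. Since $\E(g_1g_1^*\otimes g_1g_1^*)$ is the identity plus the swap,
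\begin{equation}\label{purity}
m_j=\sum_i\binom jia_i.
\end{equation}
The symmetrization of $\psi\otimes\psi$ has squared norm $\sum_i\binom ji^2a_i/\binom{2j}j\leq(2j+1)2^{-j}m_j$. Its inner product with $\E_u\xi_u^{\otimes2j}$ is $\E_u\ip{\xi_u^{\otimes j}}\psi^2\geq1$. By the Cauchy--Schwarz inequality,
$$\E K^{2j}\geq\frac{2^j}{(2j+1)m_j}.$$
It now suffices to prove that $m_{t+1}\leq1.3m_t$ for $t<j/2$. Indeed, this gives $m_j\leq2.6^{j/2}$, and so $\E K^{2j}\geq1.24^j/(2j+1)\geq1.1^{2j}$ for large $j$.

Fix $t<j/2$ and put $\ell=j-t$. For $f:Z\to\mathbb C$ let $V_if=\E_uf(u)\xi_u^{\otimes i}$, so that $\|V_if\|^2=\ip f{K^if}$. Two applications of the Cauchy--Schwarz inequality and (a) give
\begin{equation}\label{vfh}
\|V_i(fh)\|^2\leq\|f\|_{L^2}^2\|h\|_{L^4}^2\|K^{2i}\|_2^{1/2}\leq\Gamma^j\|f\|_{L^2}^2\|h\|_{L^4}^2\qquad(i\leq j).
\end{equation}
Let $w\in\mathbb C^N$ be a unit vector. For $S\subseteq[\ell]$, let $\Pi_S$ project the tensor factors in $S$ onto $\mathbb C\bar w$ and the others onto its orthogonal complement. Put $\Pi=\sum_{|S|>\ell/4}\Pi_S$. By symmetry, the contraction $\psi_t(w)$ of $\psi_t$ with $w$ satisfies
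\begin{equation}\label{contr}
\|\psi_t(w)\|^2=\sum_S\frac{|S|}\ell\|\Pi_S\psi_t\|^2\leq\frac14\|\psi_t\|^2+\|\Pi\psi_t\|^2.
\end{equation}
We have $\|\Pi_SV_\ell f\|\leq\|V_{\ell-|S|}(fh)\|$ with $h(u)=(\xi_u\cdot w)^{|S|}$, and $\|h\|_{L^4}\leq(2\sqrt\gamma)^{|S|}$ by (b). If $\gamma$ is small enough in terms of $\Gamma$, then (\ref{vfh}) yields
$$\|\Pi V_\ell f\|\leq2^j(2\sqrt\gamma)^{j/8}\Gamma^{j/2}\|f\|_{L^2}\leq(4\Gamma)^{-j}\|f\|_{L^2}\qquad\text{for all }f.$$

Now $\psi_t=V_\ell f$ for the random function $f(u)=\prod_{i\leq t}(\xi_u\cdot g_i)$, whose covariance operator is $K^t$. Write $f=f'+f''$, where $f'$ is the projection of $f$ onto the eigenspaces of $K^t$ with eigenvalue at least $\lambda=(4\Gamma)^{-3j}$. By (a),
$$
\E\|f'\|_{L^2}^2\leq\lambda^{-1/3}\|K^t\|_{4/3}^{4/3}\leq(2\Gamma)^{2j},\qquad
\E\|V_\ell f''\|^2\leq\|K^\ell\|_2\,\lambda^{1/3}\|K^t\|_{4/3}^{2/3}\leq4^{-j}.
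$$
Thus $\|\Pi\psi_t\|\leq\varepsilon:=(4\Gamma)^{-j}\|f'\|_{L^2}+\|V_\ell f''\|$. The random variable $\varepsilon$ does not depend on $w$, and $(\E\varepsilon^4)^{1/4}\leq2\cdot2^{t/4-j}\leq1/5$. By (\ref{gauss}) and (\ref{contr}),
$$m_{t+1}\leq m_t+\E\|\psi_t\|^2\big(\tfrac14\|\psi_t\|^2+\varepsilon^2\big)\leq\tfrac54m_t+\tfrac1{25}\sqrt{m_t}\leq1.3m_t.\qedhere$$
\end{proof}

\section{Weights adapted to a set of integers}
This section concerns only the set of possible inner products. Later sections use it only through Lemmas~\ref{reward} and~\ref{ladder}.

\begin{ass}\label{ass1}
Let $0<\eta<1$, let $\Lambda$ be a set of $r\geq1$ integers in $[-k,k]$, and let $T$ be an integer with $2^T\geq2^{10}k/\eta$. Put $C_0=60/\eta$, $C_1=4C_0$ and $\kappa=10^5$.
\end{ass}

Assumption~\ref{ass1} is in force throughout the section, and implied constants depend only on $\eta$. The elements of $\Lambda$ are called \emph{values}. For a real $p$ and an integer $a$, called a \emph{scale}, put
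$$N_p(a)=|\Lambda\cap[p-2^a,p+2^a]|.$$
We often use that $N_p(a)\leq N_{p'}(a+1)$ if $|p-p'|\leq2^a$. Let $l$ be a value. A scale $a$ is a \emph{doubling scale} of $l$ if $a=-1$ or $\lfloor\log N_l(a)\rfloor>\lfloor\log N_l(a-1)\rfloor$. It is \emph{good} for $l$ if
$$|\Lambda\cap[l,l+\eta2^{a-2}]|\geq N_l(a)/C_1.$$
All negative scales are good. The doubling scales of $l$ lie in $[-1,T-9]$, and the numbers $\lfloor\log N_l(a)\rfloor$ are distinct for them.

For a doubling scale $\tau$ of $l$, let $f_l(\tau)$ be the least good scale $f<T$ with $N_l(f)\geq4C_1N_l(\tau)$, or $T$ if there is none. Put $\Delta_l(\tau)=f_l(\tau)-\tau\geq1$.

\begin{lemma}\label{budget}
The sum of $\Delta_l(\tau)$ over all values $l$ and all doubling scales $\tau$ of $l$ is $O(rT)$.
\end{lemma}
\begin{proof}
Fix $b\in[-1,T-1]$. It suffices to show that $O(r)$ pairs $(l,\tau)$ satisfy $\tau\leq b<f_l(\tau)$. Let $g(l)$ be the largest good scale of $l$ not exceeding $b$. If such a pair has $\tau\leq g(l)$, then $N_l(g(l))<4C_1N_l(\tau)$, which leaves $O(1)$ choices of $\tau$ for each $l$. It remains to count the doubling scales in $(g(l),b]$.

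For an open interval $U$, put $\delta_U(p)=\min\{2^b,\operatorname{dist}(p,\mathbb R\setminus U)\}$. For a value $l\in U$, let $z_U(l)$ count the doubling scales $\tau$ of $l$ such that $2^\tau\leq\delta_U(l)$ and no good scale $g$ of $l$ satisfies $2^\tau\leq2^g\leq\delta_U(l)$. Let $z^*$ be the supremum, over all $U$ meeting $\Lambda$, of the average of $z_U$ on $\Lambda\cap U$. It is finite. As $U=\mathbb R$ is allowed, we only need $z^*=O(1)$.

Fix $U$, and let $r'=|\Lambda\cap U|$. We use a Whitney-type decomposition. Assign to each value $l\in U$ the scale $a$ with $2^{a+1}\leq\delta_U(l)<2^{a+2}$ and the cell $\lfloor l/(\eta2^{a-2})\rfloor$. A \emph{class} is a maximal run of consecutive values with the same scale and cell. Since $\delta_U$ is concave on $U$, at most two classes share a scale and a cell. For a class $I$ of scale $a$, let $I^*\subseteq U$ consist of the values within distance $2^a$ of a member of $I$. If $p\in I^*$, then $2^a\leq\delta_U(p)<5\cdot2^a$. For given $p$ this leaves at most three scales, and at most $10/\eta$ cells for each. Hence $\sum_I|I^*|\leq C_0r'$.

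Split each class $I$ into a lower half, formed by its $\lceil|I|/2\rceil$ smallest members, and an upper half. If $|I^*|\leq2C_0|I|$, then $a$ is good for every $l$ in the lower half, so $z_U(l)\leq1$. Such lower halves cover at least $r'/4$ values.

Let $V$ be any other non-empty half of a class $I$, and put $U'=U\cap(\min V-1,\max V+1)$, so that $\Lambda\cap U'=V$. For $l\in V$ let $\iota(l)\geq1$ be its rank in $V$, counted from the nearer end. A scale $\tau$ counted by $z_U(l)$ is also counted by $z_{U'}(l)$ if $2^\tau\leq\delta_{U'}(l)$. Otherwise $\tau=a+1$ or $\iota(l)\leq N_l(\tau)\leq|I^*|$. Therefore
$$z_U(l)\leq z_{U'}(l)+3+\log(|I^*|/\iota(l)).$$
The last terms sum over $V$ to at most $2\sum_{i\leq|I^*|}\log(|I^*|/i)\leq3|I^*|$. Summing over all halves, we obtain $z^*\leq\frac34z^*+3+6C_0$, as desired.
\end{proof}

A \emph{mark} is a triple $(l,a,w)$ consisting of a value, a scale and a weight. We take the following marks, with multiplicity.
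\begin{itemize}
\item[(M1)] $(l,a,100)$ for every value $l$ and every $a\in[-1,T]$.
\item[(M2)] $(l,a,4\kappa T)$ and $(l',a,4\kappa T)$ whenever $l<l'$ are consecutive values and $2^{a+1}\leq l'-l<2^{a+2}$.
\end{itemize}
For every value $l$ and every doubling scale $\tau$ of $l$, with $\Delta=\Delta_l(\tau)$, we also take these.
\begin{itemize}
\item[(M3)] $(l,a,28\kappa\Delta)$ for every $a$ such that $[a+1,a+3]$ contains $\tau$ or the next doubling scale of $l$ after $\tau$.
\item[(M4)] $(l,a,2z)$ for every $\beta\in\{1,2,4,\ldots\}$ with $\beta\leq\Delta$ and every multiple $a$ of $\beta$ with $|a-\tau|\leq3z$, where $z=2\kappa\beta^{2/3}\Delta^{1/3}$.
\end{itemize}
For $c\in[0,k]$ and $x>0$, define
$$
H_c(x)=8C_1\kappa T\,|\Lambda\cap(c,c+\eta x]|+\sum_{(l,a,w):\ |l-c|\leq2^a\leq x}w.
$$
Both terms are non-decreasing in $x$.

\begin{lemma}\label{reward}
There is a non-decreasing function $R:\mathbb R\to[0,\infty)$ with $\sup R=O(rT)$ such that the following hold for every $c\in[0,k]$, with $\delta=1+\operatorname{dist}(c,\Lambda)$.
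\begin{itemize}
\item[{\rm(i)}] $R(c+\eta x)-R(c)\geq H_c(x)$ for $x>0$.
\item[{\rm(ii)}] $R(c+x)-R(c)\geq50\min\{x,\delta\}/(\eta\delta)$ for $x>0$.
\end{itemize}
Moreover, if $l\neq l'$ are values and $|l-c|<1/4$, then $H_c(|l'-c|)\geq T$.
\end{lemma}
\begin{proof}
For fixed $l$ and $\tau$, the marks (M4) have total weight $O(\sum_\beta z^2/\beta)=O(\sum_\beta\beta^{1/3}\Delta^{2/3})=O(\Delta)$. By Lemma~\ref{budget}, all marks together have weight $O(rT)$. Put mass $8C_1\kappa T$ at each value, and for each mark $(l,a,w)$ add the density $w/(\eta2^a)$ on $[l-2^a,l+2^{a+1}]$. Let $R(p)$ be the mass of $(-\infty,p]$.

A mark counted in $H_c(x)$ gives mass $w$ to $(c,c+\eta2^a]$, so (i) holds. For (ii), use the mark (M1) of a value nearest to $c$ with $\delta\leq2^a<2\delta$. For the last assertion, use the mark (M2) of $l$ given by its neighbour on the side of $l'$.
\end{proof}

Call a scale $a$ \emph{admissible} for $c$ if $a\geq-3$ and some value $l_0$ satisfies $2^a\leq|l_0-c|<2^{a+2}$. The next lemma gives a sequence of windows around $c$ which shrinks from radius $2^T$ to radius about $2^a$. Each window carries a polynomial that is small on the values inside it, while $H_c$ is large on the values outside it.

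\begin{lemma}\label{ladder}
Let $a$ be admissible for $c\in[0,k]$, and put $\rho=2^a$ and $H=H_c$. There are integers $T-a=b_0\geq\cdots\geq b_\omega\geq3$, reals $y_1\geq\cdots\geq y_\omega>0$, and monic polynomials $P_0,\ldots,P_\omega$ of degrees $d_0\geq\cdots\geq d_\omega\geq1$ such that, with $x_i=2^{b_i}\rho$, the following hold.
\begin{itemize}
\item[{\rm(i)}] $b_\omega\leq32$, $\ \sum_{i\geq0}1/b_i\leq2$ and $\sum_{i\geq1}b_{i-1}/y_i\leq10^{-3}$.
\item[{\rm(ii)}] All roots of $P_i$ lie in $[-x_i,x_i]$, and $P_0(l-c)=0$ for every value $l$. If $i\geq1$ and $l$ is a value with $|l-c|\leq x_i$, then $|P_i(l-c)|\leq(2^{-y_i}x_i)^{d_i}$.
\item[{\rm(iii)}] If $i\geq1$ and $l$ is a value with $|l-c|>x_i$, then $H(|l-c|)\geq H(4\rho)+y_id_i$.
\item[{\rm(iv)}] $H(x_i)\geq b_{i-1}d_i$ for $i\geq1$.
\end{itemize}
\end{lemma}
\begin{proof}
We call $(b_i,y_i,P_i)$ a \emph{rung} at the scale $a+b_i$. The \emph{exact} rung at a scale $g$ has
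$$P_i(t)=\prod_{l\in\Lambda,\ |l-c|\leq2^g}(t-l+c)^2,\qquad d_i=2N_c(g),\qquad y_i=\kappa b_{i-1}\ \text{ if }i\geq1.$$
It satisfies (ii). Rung $0$ is the exact rung at scale $T$; note that $9\leq b_0\leq2T$. Given (i), both (iii) and (iv) follow from
\begin{equation}\label{jump}
H(x_i)-H(4\rho)\geq y_id_i.
\end{equation}
Define $h\geq1$ by $2^{h-1}\leq N_c(a+4)<2^h$. If $r<2^h$, put $e=T$ and omit Step 1. Otherwise define $e\geq a+3$ by $N_c(e+1)<2^h\leq N_c(e+2)$; then $e<T$. In both cases $N_c(e+1)<2^h$.

\medskip
\noindent\textbf{Step 1.} \emph{From scale $T$ to scale $e$.}
Let $W$ be the set of values within distance $2^{\min\{e,a+4\}}$ of $c$. Then $l_0\in W$ and $|W|\geq N_c(e)/2$. For $l\in W$, let $\tau_l$ be its largest doubling scale not exceeding $a+6$. We have
$$N_l(\tau_l)\geq2^{h-1},\qquad N_l(a+6)<2N_l(\tau_l),\qquad N_l(e)<2^h\leq N_l(e+3).$$
So $N_l$ first reaches $2^h$ at a doubling scale $\tau'\in[e+1,e+3]$. If $\tau'\leq a+6$, then $\tau_l\in[\tau',a+6]\subseteq[e+1,e+3]$. Otherwise $\tau'$ is the next doubling scale after $\tau_l$. In either case (M3) provides the mark $(l,e,28\kappa\Delta_l(\tau_l))$.

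Let $f=\min_{l\in W}f_l(\tau_l)$. Then $f>e$, and $f-a\leq\Delta_l(\tau_l)+6\leq7\Delta_l(\tau_l)$ for $l\in W$. If $f<T$, we add the exact rungs at the scales $f-1$ and $e$. If $f=T$, we add only the latter. The rung at scale $e$ satisfies (\ref{jump}), since the marks just found have total weight at least $2N_c(e)\kappa(f-a)$.

Suppose that $f<T$, and let $l\in W$ attain the minimum. As $f$ is good for $l$, the interval $[l,l+\eta2^{f-2}]$ contains at least $N_l(f)/C_1>2N_l(a+6)$ values. At least $N_l(f)/(2C_1)$ of them exceed $l+2^{a+6}$. In particular $\eta2^{f-2}>2^{a+6}$, and since $|l-c|\leq2^{a+4}$, these values lie in $(c+4\rho,c+\eta2^{f-1}]$. Hence
$$H(2^{f-1})-H(4\rho)\geq4\kappa TN_l(f)\geq\kappa b_0\cdot2N_c(f-1),$$
which is (\ref{jump}) for the rung at scale $f-1$.

\medskip
\noindent\textbf{Step 2.} \emph{Below scale $e$.}
Put $J=e-a$. For each power of two $\beta$ with $8\leq\beta\leq J/4$, in decreasing order, we add one rung. Its scale $g$ is the multiple of $\beta$ in $(a+\beta,a+2\beta]$, and its parameter $y_i$ is $y=\kappa\beta^{2/3}J^{1/3}$. Observe that $b_{i-1}\leq8\beta$.

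Call a value $l$ with $|l-c|\leq2^g$ \emph{heavy} if $N_l(a-\lceil2y\rceil)\geq2^{h-1}$, and \emph{light} otherwise. Since $N_c(e+1)<2^h$, the intervals of radius $2^{a-\lceil2y\rceil}$ about two heavy values intersect. Thus any two heavy values differ by at most $2^{1-2y}\rho$. Let $N$ be the number of light values.

\medskip
\noindent\textbf{Case 1.} $N\geq1$.
Let $l^*$ be a heavy value, or $c$ if there is none, and put
$$P_i(t)=(t-l^*+c)^N\prod_{l\text{ light}}(t-l+c).$$
For heavy $l$ we have $|P_i(l-c)|\leq(2^{1-2y}\rho\cdot2x_i)^N$, so (ii) holds. Let $l$ be light. As $N_l(g+1)\geq N_c(g)\geq2^{h-1}$, the function $N_l$ first reaches $2^{h-1}$ at a doubling scale $\tau\in[a-2y,g+1]$. From $N_l(e)<2^h$ we get $f_l(\tau)\geq e$, so $\Delta_l(\tau)\geq e-g-1\geq J/4\geq\beta$. The number $z$ in (M4) therefore satisfies $z\geq y$ and $|g-\tau|\leq2\beta+2y\leq3z$. Hence each light value has a mark of weight at least $2y$ at scale $g$, and (\ref{jump}) holds.

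\medskip
\noindent\textbf{Case 2.} $N=0$.
Put $P_i(t)=(t-l_0+c)^2$. As $l_0$ is heavy, (ii) holds, and every value in $[c-x_i,c+x_i]$ is within $5\rho$ of $c$. Let $l$ be a value outside this window. On the side of $l$, the last value inside the window is followed by a gap of length between $x_i-5\rho$ and $|l-c|+5\rho$. Since $x_i\geq2^9\rho$, its mark (M2) is counted in $H(|l-c|)$ but not in $H(4\rho)$. Its weight is $4\kappa T\geq2y$, so (iii) holds. The marks (M1) of $l_0$ at the scales $a+2,\ldots,g$ give $H(x_i)\geq100\beta$, so (iv) holds.

\medskip
As $\beta$ decreases, so do $g$ and $y$, and the set of light values shrinks. Hence $b_i$, $y_i$ and $d_i$ are non-increasing along all the rungs. If Step 2 adds no rung, then $b_\omega=J<32$; otherwise $b_\omega\leq16$. Finally, $\sum1/b_i\leq1+\frac14$ and
$$\sum_{i\geq1}\frac{b_{i-1}}{y_i}\leq\frac2\kappa+\frac8\kappa\sum_\beta(\beta/J)^{1/3}\leq10^{-3}.\qedhere$$
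\end{proof}

\section{The proof of Theorem~\ref{main3}}
We first fix some absolute constants. Let $\Gamma=80\cdot2^{32}$, take $\gamma$ and $j_0$ from Lemma~\ref{growth}, and choose an integer $\vartheta$ with $1.1^\vartheta>\Gamma$. Put
$$\eta=2^{-36}\gamma,\qquad D=2^\vartheta\cdot32000j_0,\qquad B=8D.$$

\begin{ass}\label{ass2}
Let $X\neq\emptyset$ be as in Theorem~\ref{main3}. Let $\Lambda=\{\ip uv\mid u,v\in X\}$ and $T=\lceil\log(2^{10}km/\eta)\rceil$, and let $R$ be given by Lemma~\ref{reward}. For non-empty $S\subseteq X$, let $c(S)\in[0,k]$ be the squared length of the mean of $S$. Choose a non-empty $Y\subseteq X$ maximizing
$$\log|Y|+9B\cdot R(c(Y)).$$
\end{ass}

Let $z$ be the mean of $Y$. Put $c=c(Y)$, $H=H_c$, $\delta=1+\operatorname{dist}(c,\Lambda)$ and $\alpha=\eta\delta/50$. For $u,v\in Y$ define
$$\xi_u=u-z,\qquad\sigma(u)=\ip{\xi_u}z,\qquad K(u,v)=\ip{\xi_u}{\xi_v},\qquad M(u,v)=\ip uv-c.$$
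Then $K$ is positive semidefinite, $M$ takes its values in $\Lambda-c$, and
\begin{equation}\label{MK}
M(u,v)=K(u,v)+\sigma(u)+\sigma(v).
\end{equation}
Let $Y_0=\{u\in Y\mid|\sigma(u)|\leq\alpha\}$. We write $\PP_S$ for probability with respect to independent uniform $u,v\in S$.

\begin{lemma}\label{nocluster}
Under Assumption~\ref{ass2}, the following hold.
\begin{itemize}
\item[{\rm(i)}] $|Y_0|\geq|Y|/2$.
\item[{\rm(ii)}] If $x\geq\delta/3$ and $w$ is a unit vector, then $\PP_{Y_0}(\ip{\xi_u}w^2>2\eta x)\leq4\cdot2^{-9BH(x)}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We may assume that $|Y|\geq2$. Removing $u$ from $Y$ increases $c(Y)$ by at least $-2\sigma(u)/(|Y|-1)$. By maximality, it increases $R(c(Y))$ by at most $2/(|Y|-1)$. So Lemma~\ref{reward}(ii) gives $\sigma(u)\geq-\alpha$. As $\sigma$ has mean zero on $Y$, Markov's inequality yields (i).

(ii) If $S=\{u\in Y_0\mid\ip{\xi_u}w>\sqrt{2\eta x}\}$ is non-empty, then $c(S)\geq c-2\alpha+2\eta x\geq c+\eta x$. By maximality and Lemma~\ref{reward}(i), $|S|\leq2^{-9BH(x)}|Y|$. Apply this to $w$ and $-w$.
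\end{proof}

\begin{lemma}\label{tails}
Under Assumption~\ref{ass2}, every value $l$ with $|l-c|\geq1/4$ satisfies
$$\PP_{Y_0}(|M|\geq|l-c|)<2^{-BH(|l-c|)}.$$
\end{lemma}
\begin{proof}
For each scale $a$ admissible for $c$, fix the data of Lemma~\ref{ladder}. As in Cartan's lemma, we choose $t_a\in[2^a,2^{a+1}]$ away from the roots, namely so that
\begin{equation}\label{cartan}
\prod_{\tau}\min\big\{1,\ 2^{-a}\big|t_a-|\tau|\big|\big\}\geq2^{-6b_id_i}\qquad(0\leq i\leq\omega),
\end{equation}
where $\tau$ runs over the roots of $P_i$ with multiplicity. To see that this is possible, take $t_a$ uniformly at random. Minus the logarithm of each factor has mean at most $2/\ln2<3$. Weighting the factors of $P_i$ by $1/(b_id_i)$ and summing over all $i$, we get mean at most $3\sum1/b_i\leq6$.

For non-empty $Z\subseteq Y_0$ and admissible $a$, define
$$\Phi(Z,a)=(|Z|/|Y_0|)^{1/8}\ \PP_Z(|M|\geq t_a)\ 2^{BH(2^{a+2})}.$$
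If $l$ is a value with $|l-c|\geq1/4$, then the scale $a'$ with $2^{a'+1}\leq|l-c|<2^{a'+2}$ is admissible, and
\begin{equation}\label{phi}
\Phi(Z,a')\geq(|Z|/|Y_0|)^{1/8}\ \PP_Z(|M|\geq|l-c|)\ 2^{BH(|l-c|)}.
\end{equation}
Suppose that the lemma fails, and choose $(Z,a)$ maximizing $\Phi$. By (\ref{phi}), $\Phi(Z,a)\geq1$. From now on all kernels are restricted to $Z$, and we use the data of Lemma~\ref{ladder} for this $a$. Put
$$\rho=2^a,\qquad E=\{|M|\geq t_a\},\qquad q=\PP_Z(E),\qquad D_i=Dd_i.$$
Since $a$ is admissible, $\delta\leq12\rho$ and $2\alpha\leq\rho/2$. By the maximality of $\Phi$, the set $E$ satisfies the hypothesis of Lemma~\ref{cycles}. By the maximality of $\Phi$, (\ref{phi}) and Lemma~\ref{ladder}(iii), we also have $\PP_Z(|M|>x_i)\leq q2^{-8y_iD_i}$ for $i\geq1$. As $|M|\leq x_0$, it follows that for $i\geq1$ and $j\leq D_i$,
\begin{equation}\label{tail}
\E\big[(4|M|/\rho)^{2j}\,1_{|M|>x_i}\big]\leq q\sum_{i'=1}^i2^{2(b_{i'-1}+2)D_{i'}-8y_{i'}D_{i'}}\leq q2^{-y_iD_i}.
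\end{equation}

\medskip
\noindent\textbf{Step 1.} \emph{Define $p_i$ by $1/p_i=1-20\sum_{i'=1}^ib_{i'-1}/y_{i'}$, so that $1\leq p_i\leq18/17$. Then}
\begin{equation}\label{schatten}
\max\{\|M^j\|_{p_i},\|K^j\|_{p_i}\}\leq(20x_i)^j\qquad(0\leq i\leq\omega,\ 0\leq j\leq D_i).
\end{equation}

We use induction on $i$. Write $x=x_i$. Let $G_M$ and $G_K$ be the maxima of $\|M^j\|_{p_i}^{1/j}$ and $\|K^j\|_{p_i}^{1/j}$ over $1\leq j\leq D_i$. By (\ref{MK}) and the binomial theorem, $|G_M-G_K|\leq2\alpha\leq x$. For $i=0$ we have $G_K\leq\max_u\|\xi_u\|^2\leq4k\leq x_0$, which suffices.

Let $i\geq1$ and $N=D_i/4$. Let $\tau_1,\ldots,\tau_N$ be the roots of $P=P_i^{D/4}$, and let $h_b$ denote the complete homogeneous symmetric polynomial of degree $b$, with $h_b=0$ for $b<0$. For $1\leq j\leq D_i$, Newton's interpolation formula gives $t^j=\varphi_j(t)+\chi_j(t)$, where
$$
\varphi_j(t)=\sum_{b=0}^{N-1}h_{j-b}(\tau_1,\ldots,\tau_{b+1})(t-\tau_1)\cdots(t-\tau_b),\qquad
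\chi_j(t)=h_{j-N}(\tau_1,\ldots,\tau_N,t)P(t).
$$
In $b+1$ variables, $h_{j-b}$ has $\binom jb$ monomials. Hence
$$\|\varphi_j(M)\|_{p_i}\leq\sum_{b<N}\binom jbx^{j-b}(G_M+x)^b\leq(2x)^j(1+G_M/x)^N.$$
If the coefficients of $\chi_j$ are replaced by their absolute values, the result is at most $(4t)^j$ for $t\geq x$. So the induction hypothesis gives
$$\|\chi_j(M)\|_{p_{i-1}}\leq(80x_{i-1})^j\leq x^j2^{5b_{i-1}D_i}.$$
Where $|M|\leq x$, Lemma~\ref{ladder}(ii) gives $|\chi_j(M)|\leq(2x)^j2^{-y_iN}$. Elsewhere $|\chi_j(M)|\leq(4|M|)^j$. By (\ref{tail}),
$$\|\chi_j(M)\|_2\leq x^j2^{-y_iD_i/8}.$$
Now $1/p_i=(1-\theta)/p_{i-1}+\theta/2$ with $40b_{i-1}/y_i\leq\theta\leq1$. By logarithmic convexity, $\|\chi_j(M)\|_{p_i}\leq x^j$. Therefore $\|M^j\|_{p_i}\leq(3x)^j(1+G_M/x)^N$ for $0\leq j\leq D_i$, and (\ref{MK}) yields
$$\|K^j\|_{p_i}\leq(4x)^j(1+G_M/x)^N.$$
By Lemma~\ref{square}, the maximum defining $G_K$ is attained at some $j>D_i/2=2N$. Hence $G_M/x\leq1+4\sqrt{1+G_M/x}$. This implies $G_M\leq19x$ and $G_K\leq20x$, proving (\ref{schatten}).

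\medskip
\noindent\textbf{Step 2.} \emph{The number $\lambda=\log(1/q)$ is at most $1000b_\omega d_\omega$.}

Suppose not, and let $i$ be the least index with $\lambda>1000b_id_i$. Let $U(t)$ be the product of $(t-\tau)/\rho$ over the roots $\tau$ of $P_i$ with $|\tau|<t_a$. By (\ref{cartan}), $|U(M)|\geq2^{-6b_id_i}$ on $E$. Outside $E$, the corresponding product over the remaining roots has absolute value at least $2^{-6b_id_i}$. By Lemma~\ref{ladder}(ii), outside $E$ we thus have $U(M)=0$ if $i=0$, and
$$|U(M)|\leq2^{(7b_i-y_i)d_i}\leq2^{-y_id_i/2}\qquad\text{if }i\geq1.$$

If $i=0$ or $\lambda\leq y_id_i$, put $N=1$ and $i'=i$. Otherwise put $N=\lceil\lambda/(y_id_i)\rceil$ and $i'=i-1$. In the latter case, the minimality of $i$ and $y_i\geq1000b_{i-1}$ give $Nd_i\leq2\lambda/y_i\leq2d_{i-1}$. In both cases,
$$Nd_i\leq D_{i'}\qquad\text{and}\qquad3\leq\zeta:=b_{i'}Nd_i\leq\lambda/500.$$
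The kernel $F=U(M)^N$ satisfies $2^{-6\zeta}\leq|F|\leq(2|M|/\rho)^{Nd_i}$ on $E$, and $|F|\leq\sqrt q$ outside $E$. Using (\ref{schatten}) and, if $i'\geq1$, (\ref{tail}) with the index $i'$, we get
$$\|F\|_{18/17}\leq(22\cdot2^{b_{i'}})^{Nd_i}\leq2^{3\zeta},\qquad\|F\|_2^2\leq q\big(2+2^{2(b_{i'}+1)Nd_i}\big)\leq2^{6\zeta}q.$$
Since $\frac34=\frac9{16}\cdot\frac{17}{18}+\frac7{16}\cdot\frac12$, it follows that $\|F\|_{4/3}\leq2^{3\zeta}q^{7/32}$. Apply Lemma~\ref{cycles} to $F'=1_E\operatorname{sign}F$. Then
$$2^{-6\zeta}q\leq\E FF'\leq\|F\|_{4/3}\|F'\|_4\leq3\cdot2^{3\zeta}q^{281/256}.$$
Thus $25\lambda/256\leq2+9\zeta\leq2+9\lambda/500$, which is impossible for $\lambda>1000$.

\medskip
\noindent\textbf{Step 3.} \emph{For $1\leq j\leq D_\omega$ and every unit vector $w$, we have $\E_u\ip{\xi_u}w^{2j}\leq(\gamma\rho/4)^j$.}

From $\Phi(Z,a)\geq1$ we get $|Z|\geq2^{-8BH(4\rho)}|Y_0|$. By Lemmas~\ref{nocluster}(ii) and~\ref{ladder}(iv),
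$$\PP_Z(\ip{\xi_u}w^2>2\eta x_i)\leq4\cdot2^{-BH(x_i)}\leq4\cdot2^{-8b_{i-1}D_i}\qquad(i\geq1).$$
Since $\ip{\xi_u}w^2\leq4k\leq2\eta x_0$, Lemma~\ref{ladder}(i) gives
$$
\E_u\ip{\xi_u}w^{2j}\leq(2\eta x_\omega)^j+4\sum_{i=1}^\omega(2\eta x_{i-1})^j2^{-8b_{i-1}D_i}\leq(2\eta\rho)^j(2^{32j}+1)\leq(\gamma\rho/4)^j.
$$

\medskip
\noindent\textbf{Step 4.} \emph{The contradiction.}

Let $j$ be even with $32000j_0d_\omega\leq j\leq D_\omega/2$. By Step 2, $q\geq2^{-j}$. As $|K|\geq\rho/2$ on $E$, we have $\mu_j=(\E K^j)^{1/j}\geq\rho/4$. By Step 1,
$$\|K^i\|_2\leq\|K^i\|_{4/3}\leq(\Gamma\rho/4)^i\qquad(i\leq D_\omega).$$
Together with Step 3, this verifies the hypotheses of Lemma~\ref{growth}, so $\mu_{2j}\geq1.1\mu_j$. Starting from $j=32000j_0d_\omega$ and doubling $\vartheta$ times, we obtain $\mu_{D_\omega}>\Gamma\rho/4$. But $\mu_{D_\omega}=\|K^{D_\omega/2}\|_2^{2/D_\omega}\leq\Gamma\rho/4$, a contradiction.
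\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Suppose that $X$ has no $m$ vectors with equal pairwise inner products. Let $l$ be a value nearest to $c$. Then $\PP_{Y_0}(|M|\geq|l-c|)=1$, so $|l-c|<1/4$ by Lemma~\ref{tails}. Apply that lemma to the nearest value other than $l$, if there is one. With the last assertion of Lemma~\ref{reward}, we get
$$\PP_{Y_0}(\ip uv\neq l)<2^{-T}<1/m.$$
Suppose that $l$ is not the common squared length. Join distinct $u,v\in Y_0$ if $\ip uv\neq l$. The average degree $d$ of this graph satisfies $(d+1)/|Y_0|<1/m$. By Tur\'an's theorem it has an independent set of size $m$, a contradiction.

Hence $l$ is the common squared length, and $\PP_{Y_0}(u\neq v)<1/2$. So $|Y_0|=1$ and $|Y|\leq2$. By the choice of $Y$ and Lemma~\ref{reward},
$$\log|X|\leq1+9B\sup R=O((s+1)T)=O(s\log(km)),$$
with absolute implied constants.
\end{proof}

\section{The proofs of Theorems~\ref{main1} and~\ref{main2}}
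We follow the base method of Deza, Erd\H{o}s and Frankl \cite{DEF} (see also \cite{Kup}), with Theorem~\ref{main3} in place of the sunflower lemma. Let $Q=k^{3C'}$, where $C'\geq1$ is a constant for which Theorem~\ref{main3} holds. Write $\F_S=\{A\in\F\mid S\subseteq A\}$.

\begin{lemma}\label{base}
Let $\F$ be an $L$-intersecting family of $k$-sets. There are families $\B_j$ of $l_j$-sets, $1\leq j\leq s+1$, with union $\B$, such that the following hold.
\begin{itemize}
\item[{\rm(i)}] Every member of $\F$ contains a member of $\B$.
\item[{\rm(ii)}] $|A\cap B|\in L\cup\{k\}$ for all $A,B\in\F\cup\B$, distinct or not.
\item[{\rm(iii)}] $|\B_j|\leq Q^{j-1}$, and $\B_1=\emptyset$ if $\F$ is non-trivial.
\end{itemize}
\end{lemma}
\begin{proof}
Among the families satisfying (i) and (ii), of which $\F$ is one, choose $\B$ with fewest members, and let $\B_j$ consist of its members of size $l_j$. Suppose that $\B$ contains a sunflower $B_1,\ldots,B_{k+1}$ with kernel $S$. Then $|S|\in L$, and every set $A$ of size at most $k$ satisfies $A\cap S=A\cap B_i$ for some $i$. Replacing the sunflower by $S$ preserves (i) and (ii), a contradiction.

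By Deza's theorem, $\B_j$ therefore has no $k^2$ members with equal pairwise intersection sizes. It is $\{l_1,\ldots,l_{j-1}\}$-intersecting. Hence $|\B_1|\leq1$, and for $j\geq2$, Theorem~\ref{main3} applied to characteristic vectors with $m=k^2$ gives $|\B_j|\leq Q^{j-1}$. By (ii), a member of $\B_1$ lies in every member of $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We show by induction on $s$ that $|\F|\leq(4Qkm)^s$ if $\F$ has no $m$-sunflower. This is clear for $s=0$. Let $B\in\B_j$ with $j\leq s$. No $m$ of the non-empty sets $A\setminus B$ with $A\in\F_B$ are pairwise disjoint, so some set of at most $km$ elements outside $B$ meets them all. For each such element $x$, the family $\F_{B\cup\{x\}}$ is $\{l_{j+1},\ldots,l_s\}$-intersecting. By Lemma~\ref{base},
$$|\F|\leq Q^s+\sum_{j=1}^sQ^{j-1}km(4Qkm)^{s-j}\leq(4Qkm)^s.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
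Assume that $n\geq4Qk$, and put $\varepsilon=2Qk/n$. Observe that $\pi_{j+1}\leq(k/n)\pi_j$.

\medskip
(i) We use induction on $s$, the case $s=0$ being clear. Suppose that all members of $\F$ contain an $l_1$-set $S$. For $x\notin S$, the family $\F_{\{x\}}$ is $\{l_2,\ldots,l_s\}$-intersecting, so
\begin{equation}\label{count}
(k-l_1)|\F|=\sum_{x\notin S}|\F_{\{x\}}|\leq(n-l_1)\pi_2,
\end{equation}
as required. Suppose that $\F$ is non-trivial. For $B\in\B_j$ with $j\geq2$, induction gives $|\F_B|\leq\pi_j$. By Lemma~\ref{base},
\begin{equation}\label{nontriv}
|\F|\leq\sum_{j=2}^{s+1}Q^{j-1}\pi_j\leq2Q\pi_2\leq\varepsilon\pi_1.
\end{equation}

(ii) Take $\mathcal T=\B_2$. Each member of $\mathcal T$ lies in at most $\pi_2$ members of $\F$, and at most $\sum_{j\geq3}Q^{j-1}\pi_j\leq2Q^2\pi_3$ members of $\F$ contain no member of $\mathcal T$. Suppose that $|\mathcal T|$ exceeds the stated maximum. By Deza's theorem, $\mathcal T$ is a sunflower with a kernel $S$ of size $l_1$. Some $A\in\F$ misses exactly $i\geq1$ elements of $S$. Then $A$ has at least $i$ elements in $B\setminus S$ for every $B\in\mathcal T$. Hence $k\geq l_1-i+(k-l_1+2)i>k$, a contradiction.

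\medskip
(iii) Since $k\varepsilon\pi_1\leq2Qk^2\pi_2$, it suffices to derive the conclusion from $|\F|>k\varepsilon\pi_1$. We use induction on $s$; for $s=1$ there is nothing to prove. By (\ref{nontriv}), all members contain an $l_1$-set $S$. By the equality in (\ref{count}), $|\F_{\{x\}}|>k\varepsilon\pi_2$ for some $x\notin S$, so induction gives $(l_3-l_2)\mid\cdots\mid(k-l_s)$.

As long as some $x\notin S$ lies in at least one and at most $\varepsilon\pi_2$ of the remaining members, delete these members. At most $(n-l_1)\varepsilon\pi_2\leq k\varepsilon\pi_1$ members are deleted, so a non-empty family $\mathcal G$ remains. For $x\in\bigcup\mathcal G\setminus S$, let $S_x$ be the intersection of all members of $\mathcal G_{\{x\}}$. By (\ref{nontriv}) applied to $\mathcal G_{\{x\}}$, we have $|S_x|\geq l_2$. Equality holds, since otherwise $|\mathcal G_{\{x\}}|\leq\pi_3\leq\varepsilon\pi_2$. If $y\in S_x\setminus S$, then $S_y\subseteq S_x$, and so $S_y=S_x$.

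Thus the distinct sets $S_x\setminus S$ are disjoint and of size $l_2-l_1$, and each member of $\mathcal G$ is the union of $S$ and some of them. If $s=2$, this gives $(l_2-l_1)\mid(k-l_2)$. If $s\geq3$, then two members of $\mathcal G_{\{x\}}$ meet in exactly $l_3$ elements, for otherwise (i) would give $|\mathcal G_{\{x\}}|\leq(k/n)\pi_2$. Hence $(l_2-l_1)\mid(l_3-l_2)$.
\end{proof}

\end{document}
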